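\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem*{Conjecture}{Conjecture}
\newtheorem*{UnnumberedTheorem}{Theorem}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Sumsets Mostly Contained in the Roots of Unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the double sum of the Legendre symbol over any two sets of size at least $p^{1/2-c(\eta)}$ is at most $1/2+\eta$ times the trivial bound. The same argument shows that the clique number of the Paley graph is at most $p^{1/3+o(1)}$.
\end{abstract}

\maketitle

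\section{Introduction}

Let $p$ be an odd prime, let $d$ be a proper divisor of $p-1$, and write $Z_d$ for the group of $d$'th roots of unity in $\FF_p$. One expects the sums $a+b$ formed from two reasonably large sets $A,B\subseteq\FF_p$ to show no preference for $Z_d$. In the central case $d=(p-1)/2$, such a preference is measured by
\[S_\chi(A,B)=\sum_{a\in A}\sum_{b\in B}\chi(a+b),\]
where, throughout this article, $\chi$ is the Legendre symbol. The classical estimate is the following \cite[Chapter 5, Exercise 8]{Vinogradov}.

\begin{UnnumberedTheorem}[Vinogradov]
All $A,B\subseteq\FF_p$ satisfy $|S_\chi(A,B)|\le\sqrt{p|A||B|}$.
\end{UnnumberedTheorem}

This says nothing when $|A||B|\le p$, although cancellation is believed to persist for far smaller sets.

\begin{Conjecture}[Paley graph conjecture]
Fix $\eps>0$. If $|A|,|B|>p^\eps$, then $S_\chi(A,B)=o(|A||B|)$ as $p\to\infty$.
\end{Conjecture}

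Karatsuba \cite{Karatsuba} deduced this from Weil's bound when one of the sets has more than $p^{1/2+\eps}$ elements. To estimate the sum for two sets of size about $\sqrt p$ is a long-standing problem; see the surveys \cite{Chang1,Chang2}. Any solution has to use that the field is prime, because every element of $\FF_p$ is a square in $\FF_{p^2}$.

Recent progress on arbitrary sets has come from Stepanov's method \cite{Stepanov}. Hanson and Petridis \cite{HP} proved that $A+B\subseteq Z_d$ forces $|A||B|\le d$, and that the clique number $\omega(G_p)$ of the Paley graph is at most $\sqrt{p/2}+1$. Their auxiliary polynomial led to the proof of S\'ark\"ozy's conjecture by Kalmynin \cite{Kalmynin}, and to its extension to all subgroups by Rudnev and Tyrrell \cite{RT}. Cochrane \cite{Cochrane} has now passed the square root.

\begin{UnnumberedTheorem}[Cochrane]
If $A+B\subseteq Z_d\cup\{0\}$, then $\min(|A|,|B|)<10d^{2/5}$. Hence $\omega(G_p)\le 10p^{2/5}$, and $|S_\chi(A,B)|<|A||B|$ whenever $|A|,|B|\ge10p^{2/5}$.
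\end{UnnumberedTheorem}

These theorems produce one sum outside $Z_d$. We show that, in a range extending a power of $p$ below the square root, about a quarter of all the sums must lie outside.

\begin{Theorem}\label{Sums}
For every $\eta>0$ there is a $c>0$ with the following property. If $p$ is sufficiently large and $A,B\subseteq\FF_p$ satisfy $|A||B|\ge p^{1-c}$ and $|A|,|B|\ge(\log p)^3$, then
\[|S_\chi(A,B)|\le\Big(\frac12+\eta\Big)|A||B|.\]
\end{Theorem}

This is less than the $o(|A||B|)$ of the conjecture, which we do not obtain. We explain at the end of the introduction where the constant $1/2$ comes from.

Our main theorem allows a general polynomial in place of $a+b$. Let $\FF$ be the algebraic closure of $\FF_p$, and let $\Phi\in\FF[x,u]$ have degree at most $g$ in each variable. Call a finite set $B\subseteq\FF$ \emph{admissible} if the polynomials $\Phi(x,b)$, $b\in B$, all have degree $g$ and their product is squarefree. For $\Phi=x+u$ and $g=1$, every finite set is admissible.

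\begin{Theorem}\label{Main}
For all $g\ge1$ and $0<\eta\le1/4$ there are $c,\delta_0,d_0>0$ with the following property. Let $d$ be an integer with $d_0\le d<p/2$. Let $A,B\subseteq\FF$ be finite, with $B$ admissible and $|A|\ge|B|\ge(\log d)^3$. For arbitrary functions $\lambda:A\to\FF^\times$ and $\mu:B\to\FF^\times$, put
\[N=|\{(a,b)\in A\times B:\ \Phi(a,b)^d=\lambda(a)\mu(b)\}|.\]
\begin{enumerate}[(i)]
\item If $|A||B|\ge d^{1-c}$, then $N\le(3/4+\eta)|A||B|$.
\item If $|A|^2|B|\ge d^{1+\eta}$, then $N\le(1-\delta_0)|A||B|$.
\end{enumerate}
\end{Theorem}

The proof gives $c\gg\eta^2/\log(g/\eta)$. To deduce Theorem \ref{Sums}, assume $|A|\ge|B|$ and apply part (i) with $\Phi=x+u$, $d=(p-1)/2$, $\mu=1$ and $\lambda=\pm1$. Each sign is then taken by $\chi(a+b)$ at most $(3/4+\eta)|A||B|$ times, and at most $|B|$ of the sums are zero. So $|S_\chi(A,B)|\le(1/2+2\eta)|A||B|+|B|$, and it remains to rescale $\eta$.

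Recall that for $p\equiv1\pmod4$, two elements of $\FF_p$ are adjacent in $G_p$ when their difference is a non-zero square. Taking $B=-A$ in Theorem \ref{Sums} gives the following.

\begin{Corollary}
For every $\eta>0$ there is a $c>0$ such that, for large $p$, every set of at least $p^{1/2-c}$ vertices of $G_p$ induces a subgraph with edge density between $1/4-\eta$ and $3/4+\eta$.
\end{Corollary}

Part (ii) has a weaker conclusion than part (i), but it reaches much smaller sets.

\begin{Corollary}\label{Clique}
Suppose that $d$ properly divides $p-1$ and that $A,B\subseteq\FF_p$ satisfy $A+B\subseteq Z_d\cup\{0\}$ and $|A|\ge|B|\ge(\log d)^3$. Then, as $d\to\infty$,
\[|A|^2|B|\le d^{1+o(1)}.\]
In particular $|A||B|\le d^{2/3+o(1)}$, and $\omega(G_p)\le p^{1/3+o(1)}$.
\end{Corollary}

\begin{proof}
With $\Phi=x+u$ and $\lambda=\mu=1$ we have $N\ge(1-1/|A|)|A||B|$. So for any fixed $\eta$, the hypothesis of part (ii) must fail once $d$ is large. For a clique $A$, take $B=-A$.
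\end{proof}

This lowers Cochrane's exponent from $2/5$ to $1/3$. It also applies in Karatsuba's unbalanced range: if $|B|=p^\eps$ it gives $|A|\le p^{(1-\eps)/2+o(1)}$, where Weil's bound gives $|A|\ll_\eps\sqrt p$.

The square-root barrier also occurs in one variable, for sums of $\chi(Q(x))$ over an interval when $Q$ is a general polynomial, and for sums over a shifted subgroup. The latter problem is attributed to Bourgain; see \cite{Chang2}.

\begin{Corollary}
For all $g\ge1$ and $\eta>0$ there is a $c>0$ such that the following holds for large $p$. Let $Q\in\FF_p[x]$ be squarefree of degree $g$. Let $X\subseteq\FF_p$ be an interval or, if $Q(0)\neq0$, a subgroup of $\FF_p^\times$. If $|X|\ge p^{1/2-c}$, then
\[\Big|\sum_{x\in X}\chi(Q(x))\Big|\le\Big(\frac12+\eta\Big)|X|.\]
\end{Corollary}

\begin{proof}
Assume $\eta\le1/4$. For an interval take $\Phi=Q(x+u)$ and $B_0=\{1,\ldots,\lfloor\eta|X|\rfloor\}$. For a subgroup take $\Phi=Q(xu)$ and $B_0=X$. Each $\Phi(x,b)$ shares a root with fewer than $g^2$ of the others, so $B_0$ has an admissible subset $B$ with $|B|\ge|B_0|/g^2$. At most $g|B|$ pairs in $X\times B$ are zeros of $\Phi$. If $c$ is small enough, part (i) therefore gives
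\[\Big|\sum_{b\in B}\sum_{a\in X}\chi(\Phi(a,b))\Big|\le\Big(\frac12+2\eta\Big)|X||B|+g|B|.\]
Every inner sum is within $2\eta|X|$ of the sum to be estimated. Now rescale $\eta$.
\end{proof}

We end the introduction with a description of the proof. Suppose that only a proportion $\delta$ of the pairs $(a,b)$ violate the equation in Theorem \ref{Main}. We choose $k\asymp\log d$ disjoint subsets of $B$, each of size $n$, and form auxiliary polynomials from the products $\prod_i\Phi(x,u_i)^d$, with $u_i$ in the $i$'th subset. Each factor is multiplied by a polynomial of degree less than $\theta n$ in $u_i$ which vanishes to a high order $m$ at the violating pairs. This adds about $(\delta/\theta)m|A|$ to the degree of each factor. In return, by the law of large numbers, the Taylor coefficients of the product at all points of $A$, up to order about $(1-\theta)km$, lie in a single space of exponentially small relative dimension. The zeros outnumber the degree when
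\[\delta<\theta(1-\theta).\]
Then \emph{all} the coefficients lie in that small space, and we show that they span too much for this to happen. The best choice is $\theta=1/2$, which explains the threshold $\delta=1/4$.

The closest earlier argument is Cochrane's. He uses products of two factors, multiplies them by monomials in $u_1,u_2$, observes that the span of their derivatives grows slowly, and rules out relations by studying the poles. Lemma \ref{Upper} builds on his observation. Lemma \ref{Interpolation} plays the part taken in his work by the Wronskian bound of Guruswami and Kopparty \cite{GK}. The multipliers are error locators in the sense of Berlekamp and Welch \cite{BW}. The use of the law of large numbers in a tensor power is familiar from Diophantine approximation \cite{FW}, and the first step of Lemma \ref{Lower} is a count of Weierstrass weights as in \cite{SV}.

\section{Two dimension estimates}

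Let $K=\FF(x)$ and $\partial=d/dx$. Write $P_e$ for the space of polynomials in $\FF[u]$ of degree less than $e$. For $u=(u_1,\ldots,u_k)$ put
\[f(x,u)=\prod_{i=1}^k\Phi(x,u_i).\]
If $V$ is a finite-dimensional $K$-subspace of $K[u_1,\ldots,u_k]$, or of $K^S$ for a finite set $S$, let $V^{(r)}$ be the $K$-span of the derivatives of order at most $r$ of its elements, and let $V^{(-1)}=0$. Differentiation induces a $K$-linear surjection from $V^{(r)}/V^{(r-1)}$ onto $V^{(r+1)}/V^{(r)}$. Therefore
\begin{equation}\label{Concave}
\dim V^{(r)}-\dim V^{(r-1)}\ \text{ is non-increasing for } r\ge0.
\end{equation}

The first estimate will count the linear conditions in Stepanov's method. A \emph{down-set} is a subset of $\ZZ_{\ge0}^k$ which is closed under decreasing coordinates.

\begin{Lemma}\label{Upper}
Let $1\le h\le J<p$. Let $\Omega$ be a finite down-set, and put $\Omega^+=\Omega+\{0,\ldots,gh\}^k$. For $0\le r<J$ define the polynomial $R_r(x,u)=f^{-d}\,\partial^r(f^{d+J})$. Then the $\FF$-span of
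\[R_r(a,u)\,u^\nu\qquad(a\in\FF,\ 0\le r<J,\ \nu\in\Omega)\]
has dimension at most $6g(kJ/h)^2|\Omega^+|$.
\end{Lemma}

\begin{proof}
Let $V$ be the $K$-span of the $f^{d+J}u^\nu$ with $\nu\in\Omega^+$. Since $\Omega^+$ is a down-set, both $f^{d+J+1}u^\nu$ and its derivative lie in $V$ whenever $\nu\in\ZZ_{\ge0}^k$ and $\nu+(g,\ldots,g)\in\Omega^+$. So $\dim V^{(1)}/V$ is at most the number of points of $\Omega^+$ having a coordinate less than $g$. Every axis-parallel line which meets $\Omega^+$ does so in more than $gh$ points, so this number is at most $k|\Omega^+|/h$. By \eqref{Concave},
\[\dim V^{(J+h)}\le\Big(1+\frac{k(J+h)}h\Big)|\Omega^+|\le\frac{3kJ}h|\Omega^+|.\]

For $s\le h$, the function $\partial^s(f^{-d})$ is $f^{-d-h}$ times a polynomial of degree at most $gh$ in each $u_i$. By the Leibniz rule, the polynomials
\[u^\nu\,\partial^sR_r\qquad(s\le h,\ r<J,\ \nu\in\Omega)\]
lie in $f^{-d-h}V^{(J+h)}$. Specialization cannot increase rank, so their values at any one point $x=\xi$ span an $\FF$-space of dimension at most $3(kJ/h)|\Omega^+|$.

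Finally, $\deg_xR_r\le gkJ$. Fix $\lfloor gkJ/h\rfloor+1\le2gkJ/h$ points $\xi\in\FF$. By Hermite interpolation, every $R_r(a,u)$ is an $\FF$-linear combination of the $(\partial^sR_r)(\xi,u)$ with $s\le h$, and the lemma follows.
\end{proof}

The second estimate is a lower bound, and it needs an interpolation lemma. We use the standard properties of reduced bases \cite{Forney}. Every $\FF[x]$-submodule of finite codimension in $\FF[x]^e$ has a basis $G_1,\ldots,G_e$ whose leading coefficient vectors are linearly independent. For any such basis, $\sum\deg G_i$ is the codimension of the submodule, and $\deg\sum C_iG_i=\max(\deg C_i+\deg G_i)$ for $C_i\in\FF[x]$.

\begin{Lemma}\label{Interpolation}
Let $S$ be admissible, with $1\le e\le|S|\le n$. Let $m$ and $D$ be positive integers with $gn(m+e)/e\le D<p$. Then for every $q\in P_e$ there is a $G\in\FF[x]\otimes P_e$ such that
\[\deg_x(G-x^Dq)<D\qquad\text{and}\qquad\Phi(x,b)^m\mid G(x,b)\ \text{ for all }b\in S.\]
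\end{Lemma}

\begin{proof}
All degrees are taken in $x$. For $m\le t\le m+e$, let $\Lambda_t$ be the module of those $G\in\FF[x]\otimes P_e$ for which $\Phi(x,b)^t\mid G(x,b)$ for all $b\in S$. By the Chinese remainder theorem,
\begin{equation}\label{CRT}
(\FF[x]\otimes P_e)/\Lambda_t\cong\bigoplus_{b\in S}\FF[x]/\Phi(x,b)^t,
\end{equation}
which has dimension $g|S|t\le eD$. Fix a reduced basis of $\Lambda_t$, and call a vector \emph{short} if it has degree at most $D$. At least one basis vector is short. Let $W_t\ne0$ be the $K$-span of the short basis vectors; it contains every short element of $\Lambda_t$. It suffices to prove that $\dim W_m=e$. Indeed, all basis vectors of $\Lambda_m$ are then short, and we can multiply them by powers of $x$ and take a linear combination.

Suppose that $\dim W_m<e$. We have $W_t^{(1)}\subseteq W_{t-1}$ for $t>m$. Two consecutive terms of the chain $W_{m+e}\subseteq\cdots\subseteq W_m$ must be equal, so some $W_t$ is closed under $\partial$. It is spanned by polynomial vectors of degree less than $p$, and repeated differentiation shows that it contains their coefficient vectors. Thus $W_t=K\otimes W$ for a subspace $W\subset P_e$ of codimension $\gamma$, where $1\le\gamma<e$.

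The leading coefficients of the short basis vectors of $\Lambda_t$ form a basis of $W$. The other $\gamma$ basis vectors therefore project, with unchanged degrees, to a reduced basis of the image of $\Lambda_t$ in $\FF[x]\otimes(P_e/W)$. So this image has codimension greater than $\gamma D$. On the other hand, by \eqref{CRT} and the coprimality of the $\Phi(x,b)$, its codimension is $gt$ times the number of common zeros of $W$ in $S$. A non-zero subspace of $P_e$ of codimension $\gamma$ has at most $\gamma$ common zeros. As $gt\le D$, this is a contradiction.
\end{proof}

\begin{Lemma}\label{Lower}
Let $k,e,n,\sigma$ and $w\ge2$ be positive integers. Let $S_1,\ldots,S_k$ be disjoint sets with admissible union, and put $S=S_1\times\cdots\times S_k$. Suppose that
\[\max(e,2kw^2)\le|S_i|\le n\qquad\text{and}\qquad ge\big(4w^2\lceil n/e\rceil\big)^k<\min(\sigma,p-\sigma).\]
If a $K$-subspace of $K^S$ is closed under $\partial$ and contains the vectors $\big(q(u)f(x,u)^\sigma\big)_{u\in S}$ for all $q\in P_e^{\otimes k}$, then its dimension is at least $(1-1/w)^{3k}|S|$.
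\end{Lemma}

\begin{proof}
For $I\subseteq\{1,\ldots,k\}$ put $S_I=\prod_{i\in I}S_i$ and $f_I=\prod_{i\in I}\Phi(x,u_i)$. Let $P_I$ be the space of polynomials over $\FF$ in the $u_i$, $i\in I$, of degree less than $e$ in each. Let $V_I\subseteq K^{S_I}$ be the $K$-span of the vectors $qf_I^\sigma$ with $q\in P_I$, and put $N_I(r)=\dim V_I^{(r)}$. With $\rho=\lceil n/e\rceil$ and $j_t=e(4w^2\rho)^t$, we prove by induction on $t=|I|$ that
\begin{equation}\label{Induction}
N_I(j_t)\ge(1-1/w)^{3t}|S_I|.
\end{equation}
Both sides equal $1$ when $t=0$. Let $t\ge1$ and put
\[L=wj_{t-1},\qquad m=2L,\qquad D=2g\rho m=gj_t/w.\]
Then $m$ divides $j_t$, and Lemma \ref{Interpolation} applies to each $S_i$ with these values of $m$ and $D$.

For $i\in I$, let $X_i$ be the set of the $g|S_i|$ roots of $\prod_{b\in S_i}\Phi(x,b)$. These sets are disjoint. When $i$ is understood we write $I'=I\setminus\{i\}$. For $\xi\in X_i$, let $N_\xi(l)$ be the dimension of the subspace of $\FF^{S_{I'}}$ spanned by the Taylor coefficients at $\xi$, of order at most $l$, of the vectors $qf_{I'}^\sigma$ with $q\in P_{I'}$.

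\medskip\noindent\emph{Step 1: the points of $X_i$ behave generically on average.} We claim that
\begin{equation}\label{Weights}
\sum_{\xi\in X_i}\sum_{l<L}\big(N_{I'}(l)-N_\xi(l)\big)\le gkL\,N_{I'}(L).
\end{equation}
Put $M=N_{I'}(L)$. Choose a basis of $V_{I'}^{(L)}$ consisting of vectors $\partial^r(qf_{I'}^\sigma)$, so that for each $l\le L$ those with $r\le l$ form a basis of $V_{I'}^{(l)}$. Write these vectors as the rows of a matrix, and choose a non-zero $M\times M$ minor $\Delta$. Each entry in column $u$ is $f_{I'}(x,u)^{\sigma-L}$ times a polynomial of degree at most $gkL$. Since $f_{I'}(x,u)$ has no root in $X_i$, the minor has at most $gkLM$ zeros in $X_i$, counted with multiplicity.

Now fix $\xi\in X_i$. For $l<L$, consider those $\FF$-linear combinations of the $M$ chosen coordinates which, applied to each vector $qf_{I'}^\sigma$, give a polynomial vanishing at $\xi$ to order greater than $l$. They form a space of dimension at least $M-N_\xi(l)$, and these spaces decrease as $l$ grows. Apply constant column operations to pass to a basis adapted to this flag. If a column belongs to $s$ of the spaces, its entry in a row of derivative order $r$ vanishes at $\xi$ to order at least $s-r$. The derivative orders of the rows add up to $\sum_{l<L}(M-N_{I'}(l))$. Hence
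\[\operatorname{ord}_\xi\Delta\ge\sum_{l<L}\big(M-N_\xi(l)\big)-\sum_{l<L}\big(M-N_{I'}(l)\big),\]
and \eqref{Weights} follows.

By \eqref{Concave} we have $N_{I'}(L)\le wN_{I'}(j_{t-1})$. By monotonicity, $\sum_{l<L}N_{I'}(l)\ge(1-1/w)LN_{I'}(j_{t-1})$. Using $|S_i|\ge2kw^2$ and the induction hypothesis, we obtain
\begin{equation}\label{LocalSum}
\sum_{\xi\in X_i}\sum_{l<L}N_\xi(l)\ge gLN_{I'}(j_{t-1})\big((1-1/w)|S_i|-kw\big)\ge gL(1-1/w)^{3t-1}|S_I|.
\end{equation}

\medskip\noindent\emph{Step 2: an auxiliary space.} For $0\le j\le j_t$, let $\mathcal A_j\subseteq V_I^{(j)}$ be the $\FF$-space of vectors
\[\sum_{r=0}^jC_r(x,u)\,\partial^r(f_I^\sigma),\qquad C_r\in\FF[x]\otimes P_I,\quad\deg_xC_r<tD.\]
The $u$-coordinate of such a vector is $f_I(x,u)^{\sigma-j}$ times a polynomial of degree less than $t(D+gj)$. Some set of $N_I(j)$ coordinates determines the elements of $V_I^{(j)}$, so
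\begin{equation}\label{AUpper}
\dim_\FF\mathcal A_{j_t}\le tgj_t(1+1/w)N_I(j_t).
\end{equation}

To bound this dimension from below, let $j\le j_t$ be a positive multiple of $m$. Let $\xi\in X_i$ be a root of $\Phi(x,b)$, where $b\in S_i$, and put $z=x-\xi$. Keeping only the coordinates with $u_i=b$ defines a map
\[\pi_\xi:\mathcal A_j\to\big(z^{\sigma-j}\FF[z]\,/\,z^{\sigma-j+m}\FF[z]\big)^{S_{I'}}.\]
This map vanishes on $\mathcal A_{j-m}$, and it depends only on the restrictions $C_r|_{u_i=b}$ modulo $z^m$.

These restrictions can be prescribed arbitrarily in $(\FF[z]/z^m)\otimes P_{I'}$, for all $i\in I$ and $\xi\in X_i$ at once. Without the condition $\deg_xC_r<tD$, this is the Chinese remainder theorem. Any term $x^s\prod_{i\in I}q_i(u_i)$ with $s\ge tD$ can then be replaced by terms of lower degree, by subtracting $x^{s-tD}\prod_{i\in I}G_i(x,u_i)$, where $G_i$ is supplied by Lemma \ref{Interpolation} for $S_i$ and $q_i$. This changes none of the restrictions modulo $z^m$. Consequently the image of $\bigoplus_\xi\pi_\xi$ is the direct sum of the images of the $\pi_\xi$, and each of these is an $\FF[z]$-module.

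\medskip\noindent\emph{Step 3: the local images.} Fix $\xi$ and $z$ as above, and let $q\in P_{I'}$. On the coordinates with $u_i=b$ we can write
\[qf_I^\sigma=z^\sigma\sum_{l\ge0}y_lz^l,\qquad y_l\in\FF^{S_{I'}}.\]
The polynomial $\Phi(x,b)/z$ does not vanish at $\xi$. So, as $q$ varies, the vectors $y_0,\ldots,y_l$ span a space of dimension $N_\xi(l)$.

For $s<L$, apply the operator $\partial^{j-s}\prod_{l<s}(z\partial-\sigma-l)$, which has order $j$ and polynomial coefficients. The result is
\[s!\,(\sigma+s)(\sigma+s-1)\cdots(\sigma+2s-j+1)\,y_s\,z^{\sigma-j+2s}+\text{higher powers of }z,\]
and by Step 2 its class lies in the image of $\pi_\xi$. The scalar factor is non-zero, because $j_t<\min(\sigma,p-\sigma)$. We may also multiply by powers of $z$. Thus for each $0\le r<m$, the leading coefficients in degree $\sigma-j+r$ of elements of the image span a space of dimension at least $N_\xi(\lfloor r/2\rfloor)$. So $\pi_\xi$ has rank at least $2\sum_{l<L}N_\xi(l)$.

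Summing over $i$ and $\xi$ and using \eqref{LocalSum}, we get
\[\dim_\FF\mathcal A_j-\dim_\FF\mathcal A_{j-m}\ge tgm(1-1/w)^{3t-1}|S_I|.\]
Adding these inequalities gives $\dim_\FF\mathcal A_{j_t}\ge tgj_t(1-1/w)^{3t-1}|S_I|$. Together with \eqref{AUpper}, this proves \eqref{Induction}. The case $t=k$ is the lemma.
\end{proof}

\section{Proof of Theorem \ref{Main}}

We keep the notation and hypotheses of Theorem \ref{Main}, and call a pair $(a,b)$ \emph{bad} if $\Phi(a,b)^d\ne\lambda(a)\mu(b)$. Both parts of the theorem come from one inequality.

\begin{Proposition}\label{Key}
Fix an integer $w\ge2$ and real numbers $\eps\in(0,1/4]$, $\theta\in(0,1/2]$ and $\delta,\beta\in(0,1)$ such that
\begin{equation}\label{Parameters}
2g\eps+(1+\eps)\frac\delta\theta<\beta\qquad\text{and}\qquad\theta':=\theta+(g+2)\eps\le1.
\end{equation}
Let $d$ be large in terms of these numbers and $g$, and let $k,n$ be integers with
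\begin{equation}\label{Sizes}
1/\beta\le k\le\log d,\qquad(\log d)^{3/2}\le n\le\sqrt d,\qquad2gn(8w^2/\eps)^k<d.
\end{equation}
Suppose that at least $kn$ elements of $B$ belong to at most $\delta|A|$ bad pairs each. Then
\[(1-1/w)^{3k}\ll k^4\Big(1+\frac d{n|A|}\Big)^2(1+3g\eps)^k\ \mathbb P\big(\mathrm{Bin}(k,\theta')\ge(1-\beta)k\big),\]
where $\mathrm{Bin}$ denotes a binomial random variable and the implied constant depends only on $g$ and $\eps$.
\end{Proposition}

\begin{proof}
Arrange $kn$ such elements into disjoint sets $B_1,\ldots,B_k$ of size $n$. Put
\[E=\lceil\theta n\rceil,\quad e=\lceil\eps n\rceil,\quad m=\Big\lceil\frac{d/|A|+n}\eps\Big\rceil,\quad J=\lceil\beta km\rceil,\quad\sigma=d+J.\]
Then $d\le\eps m|A|$ and $E\le\eps m$. For large $d$ we also have $E+e\le n$ and $e\le J\le d/2$. Since $d<p/2$, it follows that $\min(\sigma,p-\sigma)\ge d/2$.

\medskip\noindent\emph{Error locators.} For each $i$ there is a non-zero $G_i\in\FF[x,u]$ with
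\[\deg_uG_i<E,\qquad\deg_xG_i\le(1+\eps)\delta m|A|/\theta,\]
such that $(x-a)^{m+E}$ divides $G_i(x,b)$ for every bad pair $(a,b)\in A\times B_i$. Indeed, there are more than $(1+\eps)\delta m|A|n$ coefficients at our disposal, and at most $\delta|A|n(m+E)$ linear conditions on them.

Let $S_i$ be the set of $b\in B_i$ for which $G_i(x,b)$ is not the zero polynomial, and put $z_i=n-|S_i|$. Divide $G_i$ by $\prod_{b\in B_i\setminus S_i}(u-b)$. Now $\deg_uG_i<E-z_i$, and the divisibility conditions still hold for $b\in S_i$. As $z_i<E$, we have $|S_i|>n/2$. Put $S=S_1\times\cdots\times S_k$.

\medskip\noindent\emph{A small space.} Let $\Omega$ be the down-set of those $\nu\in\ZZ_{\ge0}^k$ such that $\nu_i<|S_i|$ for all $i$, and $\nu_i\ge E-z_i+e$ for at most $\beta k$ indices $i$. Let $Y\subseteq\FF^S$ be spanned by the restrictions to $S$ of the polynomials $R_r(a,u)u^\nu$ of Lemma \ref{Upper}.

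We apply that lemma with $h=e$. The set $\Omega^+$ lies in the box $0\le\nu_i<|S_i|+ge$, which has at most $(1+3g\eps)^k|S|$ points. Each point of $\Omega^+$ satisfies $\nu_i<E-z_i+(g+1)e$ for at least $(1-\beta)k$ indices. For a uniformly random point of the box these $k$ events are independent, and the $i$'th has probability
\[\frac{E-z_i+(g+1)e}{n-z_i+ge}\le\frac{E+(g+1)e}{n+ge}\le\theta'.\]
Since $J/e\ll k(1+d/(n|A|))$, we obtain
\begin{equation}\label{YUpper}
\frac{\dim Y}{|S|}\ll k^4\Big(1+\frac d{n|A|}\Big)^2(1+3g\eps)^k\ \mathbb P\big(\mathrm{Bin}(k,\theta')\ge(1-\beta)k\big).
\end{equation}

\medskip\noindent\emph{Counting zeros.} For each $i$, let $\Gamma_i$ be any of the polynomials $u^l\partial^jG_i$ with $l<e$ and $j<E$. Then $\deg_u\Gamma_i<E-z_i+e$, and $(x-a)^m$ divides $\Gamma_i(x,b)$ for every bad pair $(a,b)\in A\times S_i$. Define $H\in\FF[x]^S$ by
\[H(x,u)=f(x,u)^\sigma\prod_{i=1}^k\frac{\Gamma_i(x,u_i)}{\mu(u_i)}.\]
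By \eqref{Parameters}, its entries have degree at most
\begin{equation}\label{Degree}
k\big(2gd+(1+\eps)\delta m|A|/\theta\big)<\beta km|A|\le J|A|.
\end{equation}

Fix $a\in A$. As $J<p$, Taylor's formula gives
\[H(x,u)\equiv\Big(\sum_{r<J}\frac{R_r(a,u)}{r!}(x-a)^r\Big)\prod_{i=1}^k\Xi_i(x,u_i)\pmod{(x-a)^J},\]
where $\Xi_i(x,b)=\Phi(a,b)^d\mu(b)^{-1}\Gamma_i(x,b)$. For every $b\in S_i$ we have
\[\Xi_i(x,b)\equiv\lambda(a)\Gamma_i(x,b)\pmod{(x-a)^m},\]
because both sides vanish to order $m$ if $(a,b)$ is bad, and they are equal otherwise. So the Taylor coefficients of $\Xi_i$ at $a$ of order less than $m$, viewed as functions on $S_i$, are polynomials of degree less than $E-z_i+e$. The remaining coefficients, like all functions on $S_i$, are polynomials of degree less than $|S_i|$.

In a term of $\prod_i\Xi_i$ of order less than $J$, fewer than $\beta k$ factors can contribute a coefficient of order $m$ or more. Such a term therefore lies in the span of the $u^\nu$ with $\nu\in\Omega$. Hence the first $J$ Taylor coefficients of $H$ at $a$ belong to $Y$.

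Now apply to $H$ any linear form on $\FF^S$ which vanishes on $Y$. We get a polynomial with a zero of order at least $J$ at every $a\in A$, and by \eqref{Degree} it is identically zero. Thus $H\in K\otimes Y$, for every choice of $\Gamma_1,\ldots,\Gamma_k$.

\medskip\noindent\emph{Removing the locators.} The polynomial $G_i$ lies in the $E$-dimensional space $K\otimes P_E$. By \eqref{Concave}, the $K$-span of the $\partial^jG_i$ with $j<E$ is closed under $\partial$, and so is its image $\mathcal G_i$ in $K^{S_i}$. Take the basis of $\mathcal G_i$ in reduced echelon form. The derivative of a basis vector lies in $\mathcal G_i$ and is zero at every pivot, so it is zero. No coordinate vanishes on all of $\mathcal G_i$, and $\FF$ is infinite. So some $\FF$-linear combination $\psi_i$ of this basis has all its coordinates non-zero, and it satisfies $\partial\psi_i=0$.

Taking $K$-linear combinations of the vectors $H$, we find that $K\otimes Y$ contains
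\[\Big(q(u)f(x,u)^\sigma\prod_{i=1}^k\frac{\psi_i(u_i)}{\mu(u_i)}\Big)_{u\in S}\qquad\text{for all }q\in P_e^{\otimes k}.\]
The space $K\otimes Y$ is closed under $\partial$. Dividing the $u$-coordinate by $\prod_i\psi_i(u_i)/\mu(u_i)$ is an automorphism of $K^S$ which commutes with $\partial$. The hypotheses of Lemma \ref{Lower} hold for large $d$ by \eqref{Sizes}, since $|S_i|>n/2$ and $\lceil n/e\rceil\le2/\eps$. That lemma gives $\dim Y\ge(1-1/w)^{3k}|S|$, and comparison with \eqref{YUpper} finishes the proof.
\end{proof}

It remains to choose the parameters. From here on $d$ is large, and implied constants may depend on $g$ and $\eta$.

\begin{proof}[Proof of part (i)]
Suppose that fewer than $(1/4-\eta)|A||B|$ pairs are bad. Take
\[\delta=\frac14-\frac\eta2,\qquad\theta=\frac12,\qquad\beta=\frac{1-\eta}2,\qquad\eps=\frac{\eta^2}{100g},\qquad w=\Big\lceil\frac{200}{\eta^2}\Big\rceil.\]
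Then \eqref{Parameters} holds, and $\theta'\le1/2+\eta/4$. By Markov's inequality, at least $\eta|B|$ elements of $B$ belong to at most $\delta|A|$ bad pairs each. So Proposition \ref{Key} applies with
\[k=\lfloor\kappa\log d\rfloor,\qquad\kappa=\frac1{4\log(8w^2/\eps)},\qquad n=\Big\lfloor\min\Big(\frac{\eta|B|}{\log d},\sqrt d\Big)\Big\rfloor.\]
By Hoeffding's inequality, the probability there is at most $\exp(-\eta^2k/8)$. Both $1+3g\eps$ and $(1-1/w)^{-3}$ are at most $\exp(0.03\eta^2)$. Therefore
\[d^{\kappa\eta^2/16}\ll(\log d)^4\Big(1+\frac d{n|A|}\Big)^2.\]
The hypotheses $|A||B|\ge d^{1-c}$ and $|A|\ge|B|$ give $n|A|\gg d^{1-c}/\log d$, so the right side is $O(d^{2c}(\log d)^6)$. With $c=\kappa\eta^2/64$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of part (ii)]
Choose $0<\eps<1/(4g)$ so small that
\[32\big((g+3)\eps\big)^{1-4g\eps}\le(\eps/32)^{1-\eta/2}.\]
Take $w=2$, $\theta=\eps$, $\delta=\eps^2$ and $\beta=4g\eps$. Then \eqref{Parameters} holds, with $\theta'=(g+3)\eps$. Put $\delta_0=\delta/2$, and suppose that fewer than $\delta_0|A||B|$ pairs are bad. At least half of the elements of $B$ then belong to at most $\delta|A|$ bad pairs each. Let
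\[n=\Big\lfloor\min\Big(\frac{|B|}{2\log d},\sqrt d\Big)\Big\rfloor,\]
and let $k$ be the largest integer with $2gn(32/\eps)^k<d$. Then $(32/\eps)^k\gg d/n\ge\sqrt d$, and \eqref{Sizes} holds.

The probability in Proposition \ref{Key} is at most $2^k(\theta')^{(1-\beta)k}$, and $1+3g\eps\le2$. By the choice of $\eps$, the proposition gives
\[\Big(\frac dn\Big)^{1-\eta/2}\ll(\log d)^4\Big(1+\frac d{n|A|}\Big)^2.\]
The left side exceeds $d^{1/4}$, so $d\ge n|A|$, and we can rearrange to get $n|A|^2\ll d^{1+\eta/2}(\log d)^4$. But the hypotheses $|A|^2|B|\ge d^{1+\eta}$ and $|A|\ge|B|$ give $n|A|^2\gg\min(d^{1+\eta}/\log d,\ d^{3/2})$. This contradiction completes the proof.
\end{proof}

\end{document}
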